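\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erf}{erf}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\title{Cutoff profile for the adjacent transposition shuffle\\ and the interchange process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the shape of the cutoff for the adjacent transposition shuffle of $N$ cards. At time $N^2(\log N+s)/(2\pi^2)$ the total variation distance to equilibrium tends to $\erf(e^{-s/2}/\sqrt8)$, and at twice that time the separation distance tends to $1-\exp(-e^{-s})$. Both limits follow from an asymptotic formula for the law of the deck. The formula holds for the interchange process on a large class of weighted graphs, which contains the boxes and tori of all dimensions and the hypercube. On an arbitrary connected weighted graph with spectral gap $\gamma$, we prove that the interchange process mixes in time $O(\gamma^{-1}\log N)$, as conjectured by Oliveira.
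\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{A short history of the problem}

Lay out $N$ cards in a row and exchange each pair of neighbours at rate one. Aldous \cite{Ald} showed that the time needed to mix the deck lies between orders $N^2$ and $N^2\log N$. Wilson \cite{Wil} determined it up to a factor two. Lacoin \cite{Lac} then proved that the total variation distance falls from $1$ to $0$ at time $(1+o(1))N^2\log N/(2\pi^2)$, and that the separation distance does so twice as late.

Lacoin asked whether the transition takes place in a window of order $N^2$, as Wilson's heuristics suggest. He also asked what happens on the circle and on grids of higher dimension, where the order structure used in his proof is missing. Defant \cite{Def} recently proved cutoff on the circle, with a window at most $N^2\log\log N$, and Tang and Yang \cite{TY} extended Lacoin's theorem to inhomogeneous rates on the segment. To our knowledge the window and the profile were not known on the segment or on the circle, and cutoff was not known on grids of dimension two or more. We settle these questions here.

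\subsection{The interchange and exclusion processes}

The same shuffle can be run on any weighted graph, and is then called the interchange process. Its spectral gap $\gamma$ is that of a single card, by the theorem of Caputo, Liggett and Richthammer \cite{CLR}. Oliveira \cite{Oli} conjectured that its mixing time is always $O(\gamma^{-1}\log N)$; see \cite{HS,Alon} for this formulation. Hermon and Salez \cite{HS} proved this for the hypercube and other product graphs. The best general bound we know of is $O(\gamma^{-1}\log^2N)$, due to Alon \cite{Alon}.

More is known for the exclusion process, in which the cards have only two colours. Its cutoff profile was found by Lacoin \cite{Lac2} on the circle and by Chen \cite{Chen} on tori of fixed dimension. Hermon, Kozma and Salez \cite{HKS} proved cutoff on a broad class of graphs, which does not contain the hypercube.

The papers \cite{HKS} and \cite{Alon} are the closest to ours in method. From \cite{HKS} we take a comparison with the heat kernel (Lemma~\ref{heat}, which sharpens inequalities of \cite{AK,HS}) and the idea of treating the representations level by level. From \cite{Alon} we take the comparison with independent particles in Lemma~\ref{rough}. These tools control the representations that involve few cards, with a small loss in the eigenvalues. We add two arguments. One removes that loss (Lemma~\ref{fine}). The other controls the whole deck, by comparing it with a shuffle in which the cards can be placed one after another (Section~\ref{sec:hier}).

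\section{Models and results}

\subsection{The shuffle and its cutoff profiles}

Let $V=\{1,\dots,N\}$, $N\ge2$, carry symmetric conductances $c(x,y)\ge0$ that define a connected graph. The interchange process $(\sigma_t)$ starts from the identity of the symmetric group $\mathfrak S_N$ and jumps from $\sigma$ to $\tau_{xy}\sigma$ at rate $c(x,y)$, where $\tau_{xy}$ is the transposition of $x$ and $y$. Thus $\sigma_t(x)$ is the position of the card that started at $x$. Let $\mu$ be the uniform measure on $\mathfrak S_N$, and let
\[
h_t(\sigma):=N!\,\mathbb P(\sigma_t=\sigma)
\]
be the density of the law of $\sigma_t$. The total variation and separation distances are
\[
d(t):=\mu\big((h_t-1)_+\big),\qquad d_S(t):=1-\min_\sigma h_t(\sigma).
\]
They do not depend on the choice of initial arrangement. We set $T_{\rm mix}(\varepsilon):=\inf\{t:d(t)\le\varepsilon\}$ and $\erf(u):=\frac2{\sqrt\pi}\int_0^ue^{-r^2}\,dr$.

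The adjacent transposition shuffle is the case $c(x,y)=\one_{\{|x-y|=1\}}$.

\begin{theorem}\label{segment}
For the adjacent transposition shuffle and every $s\in\mathbb R$,
\begin{align*}
\lim_{N\to\infty}d\Big(\frac{N^2}{2\pi^2}(\log N+s)\Big)&=\erf\Big(\frac{e^{-s/2}}{\sqrt8}\Big),\\
\lim_{N\to\infty}d_S\Big(\frac{N^2}{\pi^2}(\log N+s)\Big)&=1-\exp(-e^{-s}).
\end{align*}
\end{theorem}

In particular, for $\varepsilon\in(0,1)$,
\[
T_{\rm mix}(\varepsilon)=\frac{N^2}{2\pi^2}\Big(\log N-\log\big(8\,\erf^{-1}(\varepsilon)^2\big)+o(1)\Big).
\]
A total variation profile of the same form was recently found for the Rudvalis shuffle \cite{Jia}.

\subsection{The law of the deck on a general graph}

A single card performs a random walk with heat kernel $p_t=e^{-t\Delta}$, where $\Delta g(x)=\sum_yc(x,y)(g(x)-g(y))$. Let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{N-1}$ be the eigenvalues of $\Delta$, and let $\gamma:=\lambda_1$. Set
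\[
z(t):=\sum_{j\ge1}e^{-\lambda_jt},\qquad a_t(x,y):=Np_t(x,y)-1,\qquad S_t(\sigma):=\sum_xa_t(x,\sigma(x)).
\]
The uniform mixing time of one card is $T_\infty:=\inf\{t:\max_xa_t(x,x)\le1\}$. Every graph satisfies $\gamma T_\infty\le\log N$. Our only assumption is that this bound is not nearly attained.

\begin{theorem}\label{main}
Consider a sequence of connected weighted graphs with $N\to\infty$ and
\begin{equation}\label{hyp}
\gamma T_\infty\le10^{-6}\log N.
\end{equation}
Let $t=t(N)$ satisfy $Nz(2t)\to v\in(0,\infty)$. Then
\begin{align}
\mu\Big(\big(h_t-e^{S_t-v/2}\big)^2\Big)&\longrightarrow0,\label{L2}\\
\max_{\sigma\in\mathfrak S_N}\big|h_{2t}(\sigma)-e^{S_{2t}(\sigma)}\big|&\longrightarrow0.\label{local}
\end{align}
Moreover $d(t)\to\erf(\sqrt{v/8})$ and $\mu((h_t-1)^2)\to e^v-1$.
\end{theorem}

Define $t_*$ by $Nz(2t_*)=1$. Then $t_*\ge\log N/(2\gamma)$, and $z(t+u)\le e^{-\gamma u}z(t)$ for $u\ge0$. So under \eqref{hyp} there is cutoff, with $T_{\rm mix}(\varepsilon)=t_*+O(1/\gamma)$.

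No symmetry of the graph is needed, and we have not optimized the constant in \eqref{hyp}. The assumption holds in the setting of \cite{HKS}, where $\gamma T_\infty=O(1)$. It also holds on all grids.

\begin{corollary}\label{grids}
Consider the box $\{1,\dots,n\}^d$ with $n\ge2$, or the torus $(\mathbb Z/n\mathbb Z)^d$ with $n\ge3$, with unit conductances. Let $n$ and $d$ vary in any way such that $N=n^d\to\infty$. Set
\[
(\gamma,M)=\big(4\sin^2\tfrac{\pi}{2n},\,d\big)\ \text{ for the box},\qquad(\gamma,M)=\big(4\sin^2\tfrac{\pi}{n},\,2d\big)\ \text{ for the torus}.
\]
If $2\gamma t-\log(MN)\to s\in\mathbb R$, then $d(t)\to\erf(e^{-s/2}/\sqrt8)$. Furthermore $d_S(2t)\to1-\exp(-e^{-s})$ for the box, and also for the torus if $n$ is even or $n\to\infty$.
\end{corollary}

For the hypercube ($n=2$) the cutoff is at time $(d\log2+\log d)/4$, with a window of order one. The lower bound of \cite[Section 9]{Wil} is therefore sharp to first order.

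\begin{rem}
The upper bounds pass to the exclusion process by projection. On the hypercube, start $N/2$ particles on a half-cube. The number of particles in that half-cube at time $t$ has mean $N(1+e^{-2t})/4$, and its variance is at most $N$ by negative correlation \cite[Chapter VIII]{Lig}. Chebyshev's inequality gives the lower bound $\frac14\log N-O(1)$. Hence the half-filled exclusion process on the hypercube has cutoff, a case left open in \cite{HKS}.
\end{rem}

\subsection{A bound valid on every graph}

The method behind Theorem~\ref{main} also proves Oliveira's conjecture, in the uniform distance.

\begin{theorem}\label{oliveira}
On every connected weighted graph and for all $t\ge0$,
\[
(N-1)e^{-\gamma t}\le\max_\sigma|h_t(\sigma)-1|\le\exp\big(N^2e^{-\gamma t/12}\big)-1.
\]
In particular $T_{\rm mix}(\varepsilon)\le\gamma^{-1}\big(24\log N+12\log(2/\varepsilon)\big)$ for all $\varepsilon\in(0,1)$.
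\end{theorem}

\subsection{Open questions}

Theorem~\ref{main} needs some assumption. The complete graph has a Poisson profile rather than a Gaussian one \cite{Tey}, and a clique with one more vertex attached by a sufficiently weak edge has no cutoff at all. It is nevertheless plausible that cutoff occurs at time $t_*$ on every sequence of vertex-transitive graphs. We do not prove this. In particular our results do not decide cutoff on general expanders, because the constant factor lost in Section~\ref{sec:hier} is too large when $\gamma T_\infty$ is close to $\log N$.

\subsection{Organization of the paper}

Section~\ref{sec:tools} collects the results that we borrow. In Section~\ref{sec:hier} we prove Theorem~\ref{oliveira} and a refinement of it. Section~\ref{sec:L2} contains a sharp upper bound on $\mu(h_t^2)$. In Section~\ref{sec:end} we deduce Theorem~\ref{main}, and then Corollary~\ref{grids} and Theorem~\ref{segment}.

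\subsection{Notation}

The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to counting measure, and $\|\cdot\|_B$ is the norm of the restriction to a set $B$. We write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$. For symmetric nonnegative weights $b$ on $V$ or on a subset of $V$, set
\[
H_b:=\sum_{\{x,y\}}b(x,y)(1-\tau_{xy}),\qquad\cE_b(g):=\sum_{\{x,y\}}b(x,y)(g(x)-g(y))^2,
\]
where the sums run over unordered pairs of distinct vertices. We write $H:=H_c$. These elements of the group algebra act in every orthogonal representation of $\mathfrak S_N$, and an inequality between them means an inequality of quadratic forms in all such representations. The generator of $(\sigma_t)$ is $-H$ acting on $\ell^2(\mathfrak S_N)$. By reversibility and the Cauchy--Schwarz inequality,
\begin{equation}\label{basic}
h_t(\id)=\tr e^{-tH},\qquad\mu(h_t^2)=h_{2t}(\id),\qquad\max_\sigma|h_t(\sigma)-1|=h_t(\id)-1.
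\end{equation}

Let $(\phi_j)$ be an orthonormal eigenbasis of $\Delta$. Given $\Lambda\ge\gamma$, let $\Pi$ be the projection onto the span of the $\phi_j$ with $\lambda_j<\Lambda$, and set $D:=N\max_x\Pi(x,x)$. Then
\begin{equation}\label{deloc}
1\le\tr\Pi\le D\le2e^{\Lambda T_\infty},\qquad|\Pi(x,y)|\le\frac DN,\qquad\|\Pi g\|_\infty^2\le\frac DN\|\Pi g\|^2.
\end{equation}
The upper bound on $D$ follows from $\Pi(x,x)\le e^{\Lambda T_\infty}p_{T_\infty}(x,x)$.

\section{A tool box}\label{sec:tools}

\subsection{The octopus inequality}

The octopus inequality \cite[Theorem 2.3]{CLR} says that for $o\in V$ and nonnegative numbers $(w_x)_{x\ne o}$,
\begin{equation}\label{octopus}
\Big(\sum_{x\ne o}w_x\Big)\sum_{x\ne o}w_x(1-\tau_{ox})\ \ge\sum_{\{x,y\}\not\ni o}w_xw_y(1-\tau_{xy}).
\end{equation}
Let $b$ be connected conductances on $V$ and let $B\subset V$ be nonempty. The \emph{reduction} of $b$ to $B$ is the family of conductances $r$ on $B$ such that $\cE_r(g)$ is the minimum of $\cE_b$ over all extensions of $g$ to $V$. It is obtained by removing the vertices outside $B$ one at a time with the star--mesh transformation. Applying \eqref{octopus} at each removal gives, as in \cite{CLR},
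\begin{equation}\label{reduction}
H_r\le H_b.
\end{equation}

\begin{lemma}[{\cite[Proposition 3]{HKS}}]\label{heat}
For all $s\ge0$ we have $H_{p_s}\le sH$.
\end{lemma}

\begin{proof}
We recall the argument. If $P$ is symmetric and stochastic, \eqref{octopus} gives
\[
\sum_{\{x,y\}}P(o,x)P(o,y)(1-\tau_{xy})\le\sum_{x\ne o}P(o,x)(1-\tau_{ox}).
\]
Indeed the pairs containing $o$ contribute $P(o,o)$ times the right side, and the other pairs at most $1-P(o,o)$ times the right side. Summing over $o$ yields $H_{P^2}\le2H_P$. Iterate this $n$ times from $P=1-s2^{-n}\Delta$ and let $n\to\infty$.
\end{proof}

\subsection{Decomposition of the trace into levels}

We use standard facts on the representations of $\mathfrak S_N$ \cite{Sag}. For a partition $\alpha$ of $N$, let $d_\alpha$ be the dimension of the corresponding irreducible representation, and let $\tr_\alpha$ be the trace in it. Call $N-\alpha_1$ the \emph{level} of $\alpha$. Then
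\[
h_u(\id)=\sum_{k=0}^{N-1}W_k(u),\qquad W_k(u):=\sum_{\alpha:\ \alpha_1=N-k}d_\alpha\tr_\alpha e^{-uH}.
\]
We have $W_0=1$ and $W_1(u)=(N-1)z(u)$. The following rough estimate comes from a comparison with the complete graph, as in \cite{AK,Alon}.

\begin{lemma}\label{complete}
In a representation of level $k$, all eigenvalues of $H$ are at least $k\gamma/(4\log(2N))$.
\end{lemma}

\begin{proof}
Let $s=\log(2N)/\gamma$. Then $p_s(x,y)\ge1/N-e^{-\gamma s}=1/(2N)$, so Lemma~\ref{heat} gives $sH\ge\frac1{2N}\sum_{\{x,y\}}(1-\tau_{xy})$. In the representation $\alpha$, the last sum is the scalar
\[
\binom N2-\frac12\sum_i\alpha_i(\alpha_i-2i+1)\ge\frac{N(N-\alpha_1)}2,
\]
by the formula for the character of a transposition \cite{DS}.
\end{proof}

Let $\Omega_k\subset V^k$ be the set of $k$-tuples of distinct vertices. The group acts on $V^k$ coordinatewise and preserves $\Omega_k$. We extend functions on $\Omega_k$ by zero to $V^k$. If $\xi$ is an operator on $\ell^2(V)$, we write $\xi_i$ for its action on the $i$th coordinate.

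\begin{lemma}\label{levels}
Let $1\le k\le N-1$, and let $\xi$ be a symmetric operator on $\ell^2(V)$ that preserves the space $\one^\perp$ of functions with zero sum. Suppose that $\langle f,Hf\rangle\ge\langle f,\sum_{i=1}^k\xi_if\rangle$ for all $f\in\ell^2(\Omega_k)$. Then for $u\ge0$,
\[
W_k(u)\le\binom Nk\big(\tr_{\one^\perp}e^{-u\xi}\big)^k.
\]
\end{lemma}

\begin{proof}
Let $\alpha$ have level $k$, and let $\bar\alpha$ be $\alpha$ without its first row. By the branching rule, $\alpha$ occurs $d_{\bar\alpha}$ times in $\ell^2(\Omega_k)$ and does not occur in $\ell^2(\Omega_{k-1})$. Summation over one coordinate is an equivariant map from the first space to the second, so it annihilates every copy of $\alpha$. Hence the sum $E$ of all components of level $k$ in $\ell^2(\Omega_k)$ lies in $(\one^\perp)^{\otimes k}$.

A standard tableau of shape $\alpha$ is determined by its set of entries outside the first row and by their relative order. So $d_\alpha\le\binom Nkd_{\bar\alpha}$, and $W_k(u)\le\binom Nk\tr_Ee^{-uH}$. By the min--max principle, the $j$th smallest eigenvalue of $H$ on $E$ is at least the $j$th smallest eigenvalue of $\sum_i\xi_i$ on $(\one^\perp)^{\otimes k}$. The result follows.
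\end{proof}

\subsection{Permuted sums}

For a real $N\times N$ matrix $b$, put $Z(\sigma)=\sum_xb(x,\sigma(x))$ and $w_b=\frac1N\sum_{x,y}b(x,y)^2$. We use two classical estimates, in which $C$ is an absolute constant and $\|b\|_\infty$ is the largest absolute value of an entry. The first is a Bernstein inequality \cite[Theorem 4.3]{BDR}:
\begin{equation}\label{bernstein}
\mu\big(|Z-\mu(Z)|\ge u\big)\le C\exp\Big(-\frac{u^2}{C(w_b+u\|b\|_\infty)}\Big),\qquad u>0.
\end{equation}
The second concerns nonzero matrices with zero row and column sums. In that case $Z$ has mean $0$ and variance $Nw_b/(N-1)$, and the normalized variable is within $C\|b\|_\infty/\sqrt{w_b}$ of a standard Gaussian in Kolmogorov distance \cite{Bol}.

\begin{lemma}\label{clt}
Suppose that $b=b_N$ has zero row and column sums, that $\|b\|_\infty\to0$ and that $w_b\to w\in[0,\infty)$. Let $Z_r(\sigma)=\sum_xb(x,\sigma(x))^r$, and let $G$ be a centred Gaussian of variance $w$. Then $\mu(\varphi(Z_1))\to\mathbb E\varphi(G)$ for every continuous $\varphi$ of at most exponential growth. Moreover $Z_2\to w$, and $Z_r\to0$ for $r\ge3$, in $L^p(\mu)$ for every $p<\infty$.
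\end{lemma}

\begin{proof}
The variable $Z_1$ converges in law to $G$, by the second estimate if $w>0$ and by Chebyshev's inequality if $w=0$. By \eqref{bernstein}, each of its exponential moments stays bounded. The statement on $Z_2$ is \eqref{bernstein} for the matrix with entries $b(x,y)^2$, since $\mu(Z_2)=w_b$. Finally $|Z_r|\le\|b\|_\infty^{r-2}Z_2$.
\end{proof}

\section{Proof of Theorem \ref{oliveira}: comparison with a hierarchical shuffle}\label{sec:hier}

\subsection{Strategy}

We prove the following proposition, which holds on every connected weighted graph. Its second part is needed for Theorem~\ref{main}.

\begin{proposition}\label{whole}
For all $u\ge0$ and $\Lambda\ge\gamma$,
\begin{align}
h_{6u}(\id)&\le\exp\big(N^2e^{-\gamma u/2}\big),\label{whole1}\\
h_{12(u+4\log N/\Lambda)}(\id)&\le\exp\Big(\frac{2ND\Lambda}\gamma\,e^{-\gamma u}\Big).\label{whole2}
\end{align}
\end{proposition}

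The upper bound of Theorem~\ref{oliveira} follows from \eqref{whole1} and \eqref{basic}. The lower bound follows from $h_t(\id)-1\ge W_1(t)$.

To prove the proposition we introduce a shuffle in which card $m$ walks on the set of sites occupied by cards $1,\dots,m$. It is a continuous-time relative of the Fisher--Yates algorithm. Its return probability can be bounded one card at a time, by conditioning on the trajectories of the higher cards; conditioning of this kind goes back to Morris \cite{Mor}. Averaging its generator over all renumberings of the cards gives an ordinary interchange generator, and convexity of the trace transfers the bound to the latter. It then remains to choose rates for which every card mixes quickly and the average is at most a constant times $H$.

\subsection{The hierarchical shuffle}

Suppose that each set $B\subset V$ with $|B|\ge2$ carries conductances $r_B$. An \emph{$m$-kernel of duration $u$} is a finite product of composable matrices of two kinds:
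\begin{itemize}
\item heat kernels of networks $(B,r_B)$ with $|B|=m$, whose times add up to $u$;
\item matrices of bijections between two sets of size $m$.
\end{itemize}
Such a kernel is doubly stochastic, and its transpose is again an $m$-kernel of duration $u$. Let $q_m(u)$ be the supremum of the entries of all these kernels. We write $\mathbf E_m$ for the average over a uniformly chosen subset $B\subset V$ of size $m$.

\begin{lemma}\label{hier}
If $\sum_{m=2}^N\frac2m\,\mathbf E_m[H_{r_B}]\le C_1H$ for some $C_1>0$, then $h_{C_1u}(\id)\le\prod_{m=2}^Nm\,q_m(u)$ for all $u\ge0$.
\end{lemma}

\begin{proof}
Put $B_m(\sigma)=\sigma(\{1,\dots,m\})$. Consider the chain on $\mathfrak S_N$ that jumps from $\sigma$ to $\tau_{xy}\sigma$ at rate
\[
r_{B_m(\sigma)}(x,y),\qquad\text{where }m=\max\big(\sigma^{-1}(x),\sigma^{-1}(y)\big).
\]
This jump changes neither $m$ nor $B_m$, so the generator $-K$ of the chain is a symmetric matrix.

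For $\pi\in\mathfrak S_N$, let $K^\pi$ be the conjugate of $K$ by the bijection $\sigma\mapsto\sigma\pi$. In the average of $K^\pi$ over $\pi$, the rate of the jump $\sigma\to\tau_{xy}\sigma$ is the rate above, averaged over a uniform permutation. For a uniform permutation, $B_m$ is a uniform $m$-set and card $m$ is uniformly placed in it. The averaged rate is therefore
\[
\sum_{m=2}^N\frac2m\,\mathbf E_m\big[\one_{\{x,y\in B\}}\,r_B(x,y)\big],
\]
whatever $\sigma$ is. Hence
\[
\frac1{N!}\sum_\pi K^\pi=\sum_{m=2}^N\frac2m\,\mathbf E_m[H_{r_B}]\le C_1H.
\]
The map $A\mapsto\tr e^{-uA}$ is convex and nonincreasing on symmetric matrices, and all the $K^\pi$ have the same spectrum. Thus
\begin{equation}\label{convex}
h_{C_1u}(\id)=\tr e^{-C_1uH}\le\tr e^{-uK}.
\end{equation}

We now bound the diagonal of $e^{-uK}$. In this chain, card $m$ jumps from its position $x$ to $y\in B_m$ at rate $r_{B_m}(x,y)$, and it sends the lower card at $y$ to $x$. The set $B_m$ is determined by the positions of the cards above $m$. So the chain can be constructed by generating the trajectories of cards $N,N-1,\dots,1$ in this order.

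Fix the trajectories of the cards above $m$ on $[0,u]$. Between their jumps, $B_m$ is constant and card $m$ walks on $(B_m,r_{B_m})$. When a higher card jumps from $x\notin B_m$ to $y\in B_m$, the site $y$ is replaced by $x$ in $B_m$, and card $m$ is moved to $x$ if it was at $y$. This is a bijection from the old set to the new one. An exchange between two higher cards has no effect on card $m$. The conditional law of the final position of card $m$ is therefore a row of an $m$-kernel of duration $u$, and it gives mass at most $q_m(u)$ to each site.

Integrating out cards $1,2,\dots,N$ in turn, we get $e^{-uK}(\sigma,\sigma)\le\prod_{m\ge2}q_m(u)$ for every $\sigma$. Sum over $\sigma$ and use \eqref{convex}.
\end{proof}

\subsection{Choice of the rates}

Fix $\Lambda\ge\gamma$. Let $|B|=m\ge2$, and set $\beta=m/N$ and $\ell=\frac12\log(1/\beta)$. For $\theta\in\{\gamma,\Lambda\}$ write $P_\theta=p_{\ell/\theta}$. Define conductances on $V$ by
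\[
c_B(x,y):=\beta c(x,y)+\big(\gamma P_\gamma(x,y)+\Lambda P_\Lambda(x,y)\big)\big(\one_B(x)+\one_B(y)\big),
\]
and let $r_B$ be the reduction of $c_B$ to $B$.

The point of this choice is that $c_B$ is small on average. By \eqref{reduction} and Lemma~\ref{heat},
\[
\mathbf E_m[H_{r_B}]\le\mathbf E_m[H_{c_B}]=\beta H+2\beta\big(\gamma H_{P_\gamma}+\Lambda H_{P_\Lambda}\big)\le\beta(1+4\ell)H.
\]
Since $\sum_{m=1}^N\log(N/m)\le N$, we obtain
\begin{equation}\label{six}
\sum_{m=2}^N\frac2m\,\mathbf E_m[H_{r_B}]\le\frac2N\sum_{m=2}^N\Big(1+2\log\frac Nm\Big)H\le6H.
\end{equation}
On the other hand, $r_B$ mixes well for \emph{every} set $B$.

\begin{lemma}\label{nash}
Let $g$ be a function on $B$ with zero sum. Then $\cE_{r_B}(g)\ge\frac\gamma2\|g\|_B^2$. If in addition $\sum_B|g|\le2$ and $\|g\|_B^2\ge2D\Lambda/(m\gamma)$, then $\cE_{r_B}(g)\ge\frac\Lambda8\|g\|_B^2$.
\end{lemma}

\begin{proof}
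Extend $g$ to $V$ so that $R:=\cE_{r_B}(g)=\cE_{c_B}(g)$. For $\theta\in\{\gamma,\Lambda\}$, Jensen's inequality gives
\[
R\ge\beta\cE_c(g)+\theta\sum_{x\in B}\sum_{y\in V}P_\theta(x,y)(g(x)-g(y))^2\ge\beta\cE_c(g)+\theta\|g-P_\theta g\|_B^2.
\]
Let $g_\theta$ be the component of $g$ on the eigenvalues of $\Delta$ smaller than $\theta$. Then
\[
\|P_\theta(g-g_\theta)\|^2\le e^{-2\ell}\|g-g_\theta\|^2\le\beta\cE_c(g)/\theta.
\]
Combining the two displays, we get
\begin{equation}\label{approx}
\theta\|g-P_\theta g_\theta\|_B^2\le2R.
\end{equation}
For $\theta=\gamma$ the function $P_\theta g_\theta$ is constant. As $g$ has zero sum on $B$, the first claim follows.

For $\theta=\Lambda$, write $P_\Lambda g_\Lambda=\bar g+w$, where $\bar g$ is the mean of $g$ over $V$. Then $\Pi w=w$ and $\|w\|^2\le\cE_c(g)/\gamma\le R/(\beta\gamma)$. So $\|w\|_\infty^2\le DR/(m\gamma)$ by \eqref{deloc}. Using \eqref{approx} and the assumptions on $g$,
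\begin{align*}
\|g\|_B^2&=\sum_{B}g\,(g-P_\Lambda g_\Lambda)+\sum_Bg\,w\\
&\le\|g\|_B\sqrt{\frac{2R}\Lambda}+2\sqrt{\frac{DR}{m\gamma}}\ \le\ 2\|g\|_B\sqrt{\frac{2R}\Lambda}.
\end{align*}
This is the second claim.
\end{proof}

\subsection{Proof of Proposition \ref{whole}}

By the first part of Lemma~\ref{nash}, an $m$-kernel of duration $u$ contracts functions with zero sum by a factor $e^{-\gamma u/2}$. Hence $mq_m(u)\le1+me^{-\gamma u/2}$. Lemma~\ref{hier} and \eqref{six} now give \eqref{whole1}.

For \eqref{whole2}, follow one row of an $m$-kernel as time increases, and let $g$ be this row minus $1/m$. It has zero sum, $\sum|g|\le2$, and initially $\|g\|^2\le1$. Bijections preserve $\|g\|$, and along a heat kernel the derivative of $\|g\|^2$ is $-2\cE_{r_B}(g)$. By Lemma~\ref{nash}, $\|g\|^2$ decays at rate at least $\Lambda/4$ while it exceeds $\vartheta:=2D\Lambda/(m\gamma)$, and at rate at least $\gamma$ at all times. Since $\vartheta\ge1/N$, at time $u':=u+4\log N/\Lambda$ we have $\|g\|^2\le\vartheta e^{-\gamma u}$. The same bound holds for columns.

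Write a kernel $Q$ of duration $2u'$ as a product $Q_1Q_2$ of two kernels of duration $u'$. By the Cauchy--Schwarz inequality,
\[
Q(x,y)-\frac1m=\sum_{x'}\Big(Q_1(x,x')-\frac1m\Big)\Big(Q_2(x',y)-\frac1m\Big)\le\vartheta e^{-\gamma u}.
\]
So $mq_m(2u')\le1+2D\Lambda\gamma^{-1}e^{-\gamma u}$, and Lemma~\ref{hier} gives \eqref{whole2}.\qed

\section{A sharp upper bound on the $L^2$ norm}\label{sec:L2}

\subsection{Decomposition of the proof}

From now on we work under the assumptions of Theorem~\ref{main}, we take $N$ large, and we fix $\Lambda:=1000\gamma$. By \eqref{hyp} and \eqref{deloc}, and because $e^{-2\gamma t}\le z(2t)\le Ne^{-2\gamma t}$, we have
\begin{equation}\label{sizes}
D\le N^{1/200},\qquad\log N-O(1)\le2\gamma t\le2\log N+O(1).
\end{equation}

\begin{proposition}\label{upper}
We have $\limsup_{N\to\infty}\mu(h_t^2)\le e^v$.
\end{proposition}

Recall that $\mu(h_t^2)=\sum_kW_k(2t)$. We split the levels into three ranges and prove that
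\begin{align}
\textstyle\sum_{k>N^{0.99}}W_k(2t)&\to0,\label{high}\\
W_k(2t)&\le2^{-k}&&\text{for }N^{0.1}<k\le N^{0.99},\label{mid}\\
W_k(2t)&\le(v+o(1))^k/k!&&\text{for }k\le N^{0.1},\label{low}
\end{align}
where the term $o(1)$ does not depend on $k$. These three estimates imply the proposition.

\subsection{High levels: proof of \eqref{high}}

Apply \eqref{whole2} with $u=\log N/(30\gamma)$. The time on its left side is $0.448\log N/\gamma$, which is less than $t$. Since $h_s(\id)$ is nonincreasing in $s$,
\[
\log h_t(\id)\le2000\,DN^{29/30}\le N^{0.98}.
\]
By Lemma~\ref{complete} and \eqref{sizes}, $W_k(2t)\le e^{-k/9}W_k(t)$ for every $k$. The sum in \eqref{high} is therefore at most $\exp(N^{0.98}-N^{0.99}/9)$, which tends to $0$.

\subsection{Intermediate levels: proof of \eqref{mid}}

We first pass to conductances whose total at each vertex is under control. Let
\[
s_0:=N^{-0.1}/\gamma,\qquad c':=p_{s_0}/s_0,\qquad H':=H_{c'}.
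\]
Then $H'\le H$ by Lemma~\ref{heat}, and $\sum_yc'(x,y)\le1/s_0$. The Laplacian $\Delta'$ of $c'$ has the eigenfunctions $\phi_j$, with eigenvalues $\lambda_j'=(1-e^{-s_0\lambda_j})/s_0$. In particular
\begin{equation}\label{primes}
\lambda_j'=\lambda_j-O(\gamma N^{-0.1})\ \text{ if }\lambda_j<\Lambda,\qquad\lambda_j'\ge990\gamma\ \text{ if }\lambda_j\ge\Lambda.
\end{equation}

The next lemma is the argument of \cite{Alon}, applied with all the eigenvalues below $\Lambda$ set apart instead of only the eigenvalue $0$.

\begin{lemma}\label{rough}
Let $P:=e^{-\Delta'/(10\gamma)}$ and $\xi:=10\gamma(1-P)-10^{-3}\gamma$. For $k\le N^{0.99}$ and $f\in\ell^2(\Omega_k)$,
\[
\langle f,H'f\rangle\ge\Big\langle f,\sum_{i=1}^k\xi_if\Big\rangle.
\]
The eigenvalue of $\xi$ on $\phi_j$ is at least $-10^{-3}\gamma$ for $j=0$, at least $0.95\gamma$ for $j\ge1$, and at least $9\gamma$ if $\lambda_j\ge\Lambda$.
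\end{lemma}

\begin{proof}
The bounds on the eigenvalues follow from \eqref{primes} and $10(1-e^{-0.1})>0.9516$.

The quantity $\langle f,\sum_i(1-P_i)f\rangle$ is the Dirichlet form of $k$ independent walks on $V^k$. Its transitions inside $\Omega_k$ also appear in $\langle f,H_Pf\rangle$, with the same rates. Its transitions between $\Omega_k$ and the complement contribute $\sum_{\mathbf x\in\Omega_k}f(\mathbf x)^2\sum_{i\ne l}P(x_i,x_l)$.

We have $P\le\Pi+e^{-99}$ as operators. So for $A=\{x_1,\dots,x_k\}$, \eqref{deloc} and \eqref{sizes} give
\[
\sum_{i\ne l}P(x_i,x_l)\le\langle\one_A,P\one_A\rangle\le\frac{k^2D}N+ke^{-99}\le10^{-4}k.
\]
Hence $\langle f,H_Pf\rangle\ge\langle f,\sum_i(1-P_i)f\rangle-10^{-4}k\|f\|^2$. Finally $H'\ge10\gamma H_P$, by Lemma~\ref{heat} applied to $c'$.
\end{proof}

At most $D$ eigenvalues of $\Delta$ lie below $\Lambda$. Thus, by \eqref{sizes},
\[
\tr_{\one^\perp}e^{-2t\xi}\le De^{-1.9\gamma t}+Ne^{-18\gamma t}\le N^{-0.94}.
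\]
Since $H\ge H'$, Lemma~\ref{levels} gives $W_k(2t)\le(eN^{0.06}/k)^k$. This proves \eqref{mid}.

\subsection{Low levels: proof of \eqref{low}}

At low levels we can only afford an error $o(\gamma/\log N)$ per card in the eigenvalues. We obtain it by induction on the number of cards. If the cards are mostly in fast modes, Lemma~\ref{rough} leaves room to spare. Otherwise one card has a large component in the slow modes. That component is so spread out that it hardly interacts with the other cards, and the card can be removed.

\begin{lemma}\label{fine}
Let $\psi:=\min(\Delta',3\gamma)$, defined by spectral calculus. For $k\le N^{0.1}$ and $f\in\ell^2(\Omega_k)$,
\[
\langle f,H'f\rangle\ge\Big\langle f,\sum_{i=1}^k\psi_if\Big\rangle-k\gamma N^{-1/3}\|f\|^2.
\]
\end{lemma}

\begin{proof}
Write $H'_{(k)}$ for the action of $H'$ on $\ell^2(V^k)$, and $I_k$ for multiplication by the indicator of $\Omega_k$. These two operators commute. Let $e_k$ be the smallest eigenvalue of
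\[
A_k:=H'_{(k)}-I_k\Big(\sum_{i\le k}\psi_i\Big)I_k\qquad\text{on }\ell^2(\Omega_k).
\]
Clearly $e_1\ge0$. It is enough to show that $e_k\ge\min(0,e_{k-1}-\gamma N^{-1/3})$ for $2\le k\le N^{0.1}$. Let $f$ be a unit eigenvector of $A_k$ for $e_k$.

Suppose first that $\|\Pi_if\|^2\le1/2$ for every $i$. Lemma~\ref{rough} gives $\langle f,H'f\rangle\ge k(4.5-10^{-3})\gamma$. Since $\psi\le3\gamma$, we get $e_k\ge0$.

Otherwise, after permuting the coordinates, we may assume that $F:=\Pi_kf$ satisfies $\|F\|^2>1/2$. The function $F$ is supported on $\Omega_{k-1}\times V$, and by \eqref{deloc},
\begin{equation}\label{flat}
F(\mathbf y,x)^2\le\frac DN\sum_{x'}F(\mathbf y,x')^2\qquad(\mathbf y\in\Omega_{k-1},\ x\in V).
\end{equation}
In particular $\|F-I_kF\|\le\eta:=\sqrt{kD/N}$. We have $\langle f,I_kF\rangle=\|F\|^2$, so testing the eigenvalue equation against $I_kF$ gives
\begin{equation}\label{test}
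e_k\|F\|^2=\langle f,A_kI_kF\rangle\ge\Big\langle f,\Big(H'_{(k)}-\sum_{i\le k}\psi_i\Big)F\Big\rangle-3k\gamma\eta.
\end{equation}

For a pair $e$ of vertices, let $U_e$ be the action of the transposition $\tau_e$ on the first $k-1$ coordinates. Expanding $1-U_e\otimes\tau_e$, we find
\[
H'_{(k)}=H'_{(k-1)}+\Delta'_k-J,\qquad J:=\sum_ec'(e)\,(1-U_e)\otimes(1-\tau_e),
\]
where $H'_{(k-1)}$ acts on the first $k-1$ coordinates. The operator $H'_{(k-1)}+\Delta'_k-\sum_{i\le k}\psi_i$ commutes with $\Pi_k$. Also $\Delta'\ge\psi$, and each function $F(\cdot,x)$ is supported on $\Omega_{k-1}$. Therefore
\begin{equation}\label{induct}
\Big\langle f,\Big(H'_{(k-1)}+\Delta'_k-\sum_{i\le k}\psi_i\Big)F\Big\rangle\ge\Big\langle F,\Big(H'_{(k-1)}-\sum_{i<k}\psi_i\Big)F\Big\rangle\ge e_{k-1}\|F\|^2.
\end{equation}

It remains to bound the interaction $J$. The operator $(1-U_e)\otimes(1-\tau_e)$ is positive semidefinite, has norm at most $4$, and is supported on the tuples $(\mathbf y,x)$ such that $e$ contains $x$ and some coordinate of $\mathbf y$. Hence $0\le J\le4w$, where $w$ denotes multiplication by
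\[
w(\mathbf y,x):=\sum_ec'(e)\,\one_{\{x\in e,\ e\cap\mathbf y\ne\emptyset\}}.
\]
We have $w\le1/s_0$ and $\sum_xw(\mathbf y,x)\le2k/s_0$. So $\langle f,Jf\rangle\le4/s_0$, and $\langle F,JF\rangle\le8\eta^2/s_0$ by \eqref{flat}. The Cauchy--Schwarz inequality for $J$ gives $|\langle f,JF\rangle|\le6\eta/s_0$.

Together with \eqref{test} and \eqref{induct}, this yields
\[
e_k\ge e_{k-1}-2\big(3k\gamma+6/s_0\big)\eta\ge e_{k-1}-18\gamma N^{0.1}N^{-0.4475}\ge e_{k-1}-\gamma N^{-1/3}.\qedhere
\]
\end{proof}

Apply Lemma~\ref{levels} to the operator $\psi-\gamma N^{-1/3}$. By \eqref{sizes} and \eqref{primes},
\[
\tr_{\one^\perp}e^{-2t(\psi-\gamma N^{-1/3})}\le(1+o(1))\big(z(2t)+Ne^{-6\gamma t}\big)=\frac{v+o(1)}N.
\]
Since $\binom Nk\le N^k/k!$, this proves \eqref{low} and completes the proof of Proposition~\ref{upper}.

\section{Identification of the profile}\label{sec:end}

\subsection{Proof of Theorem \ref{main}}

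We exhibit explicit functions whose correlation with $h_t$ accounts for all of the norm allowed by Proposition~\ref{upper}. Set
\[
F_k(\sigma):=\sum_{A\subset V,\ |A|=k}\ \prod_{x\in A}a_t(x,\sigma(x)),\qquad F_0:=1.
\]

\begin{lemma}\label{correl}
For each fixed $k$, $\liminf_{N\to\infty}\mu(h_tF_k)\ge v^k/k!$.
\end{lemma}

\begin{proof}
Let $k\ge1$. For $\mathbf j\in\{1,\dots,N-1\}^k$, let $\lambda_{\mathbf j}=\sum_i\lambda_{j_i}$, and let $\Phi_{\mathbf j}$ be the restriction of $\phi_{j_1}\otimes\dots\otimes\phi_{j_k}$ to $\Omega_k$. Since $a_t=N\sum_{j\ge1}e^{-\lambda_jt}\phi_j\otimes\phi_j$,
\[
\mu(h_tF_k)=\mathbb E[F_k(\sigma_t)]=\frac{N^k}{k!}\sum_{\mathbf j}e^{-t\lambda_{\mathbf j}}\langle\Phi_{\mathbf j},e^{-tH}\Phi_{\mathbf j}\rangle.
\]
All the terms are nonnegative. We keep those in which every $\lambda_{j_i}$ is less than $\Lambda$. For such a term $\|\phi_{j_i}\|_\infty^2\le D/N$, and hence $1-k^2D/N\le\|\Phi_{\mathbf j}\|^2\le1$.

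In $\langle\Phi_{\mathbf j},H\Phi_{\mathbf j}\rangle$, the transitions that move one coordinate also occur for independent walks, so they contribute at most $\lambda_{\mathbf j}$. Consider the exchange of two coordinates carrying the eigenfunctions $\phi$ and $\phi'$. We have
\[
\big(\phi(x)\phi'(y)-\phi(y)\phi'(x)\big)^2\le\frac{2D}N\Big[(\phi(x)-\phi(y))^2+(\phi'(x)-\phi'(y))^2\Big],
\]
so the exchanges contribute at most $2k^2\Lambda D/N$ in total. By Jensen's inequality for the spectral measure of $\Phi_{\mathbf j}$, and by \eqref{sizes},
\[
\langle\Phi_{\mathbf j},e^{-tH}\Phi_{\mathbf j}\rangle\ge\|\Phi_{\mathbf j}\|^2\exp\Big(-t\,\frac{\langle\Phi_{\mathbf j},H\Phi_{\mathbf j}\rangle}{\|\Phi_{\mathbf j}\|^2}\Big)\ge(1-o(1))e^{-t\lambda_{\mathbf j}},
\]
uniformly over the terms kept. Finally $N\sum_{0<\lambda_j<\Lambda}e^{-2t\lambda_j}\to v$, because the other eigenvalues contribute at most $N^2e^{-2\Lambda t}=o(1)$ to $Nz(2t)$.
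\end{proof}

\begin{proof}[Proof of \eqref{L2}]
The matrix $a_t$ has zero row and column sums. It also satisfies
\[
\|a_t\|_\infty=\max_xa_t(x,x)\le e^{-\gamma(t-T_\infty)}\to0,\qquad\frac1N\sum_{x,y}a_t(x,y)^2=Nz(2t)\to v.
\]
So Lemma~\ref{clt} applies to it, with $Z_1=S_t$ and $w=v$.

Define the Hermite polynomials $\mathsf H_k$ by $\sum_k\theta^k\mathsf H_k(u)=e^{\theta u-\theta^2v/2}$. They are orthogonal for the centred Gaussian law of variance $v$, with squared norms $v^k/k!$. We have the identity of formal power series
\[
\sum_k\theta^kF_k=\exp\Big(\sum_{r\ge1}(-1)^{r-1}\frac{\theta^rZ_r}r\Big).
\]
It shows that $F_k$ is a fixed polynomial in $Z_1,\dots,Z_k$, which reduces to $\mathsf H_k(Z_1)$ when $Z_2=v$ and $Z_3=\dots=Z_k=0$. By Lemma~\ref{clt}, $\|F_k-\mathsf H_k(S_t)\|_\mu\to0$.

Fix $n$, and set $G_n=\sum_{k\le n}F_k$ and $m_n=\sum_{k\le n}v^k/k!$. Using Lemma~\ref{clt} again,
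\[
\|G_n\|_\mu^2\to m_n,\qquad\|G_n-e^{S_t-v/2}\|_\mu^2\to e^v-m_n.
\]
Proposition~\ref{upper} and Lemma~\ref{correl} give
\[
\limsup_{N\to\infty}\|h_t-G_n\|_\mu^2\le e^v-2m_n+m_n=e^v-m_n.
\]
Thus $\limsup\|h_t-e^{S_t-v/2}\|_\mu\le2\sqrt{e^v-m_n}$. Let $n\to\infty$.
\end{proof}

Let $G$ be a centred Gaussian of variance $v$. By \eqref{L2} and Lemma~\ref{clt},
\[
d(t)\to\mathbb E\big[(e^{G-v/2}-1)_+\big]=\erf\big(\sqrt{v/8}\big),\qquad\mu(h_t^2)\to\mathbb E\big[e^{2G-v}\big]=e^v.
\]

\begin{proof}[Proof of \eqref{local}]
For every $\pi\in\mathfrak S_N$,
\begin{equation}\label{Sformula}
S_{2t}(\pi)=N\sum_{j\ge1}e^{-2t\lambda_j}\langle\phi_j,\phi_j\circ\pi\rangle,\qquad\text{so that}\qquad|S_{2t}(\pi)|\le Nz(2t).
\end{equation}
By passing to subsequences, it suffices to prove that $h_{2t}(\pi)\to e^\rho$ whenever $\pi=\pi_N$ satisfies $S_{2t}(\pi)\to\rho$.

Since $h_t(\sigma^{-1})=h_t(\sigma)$, the semigroup property reads $h_{2t}(\pi)=\mu\big(h_t(\sigma)h_t(\sigma\pi^{-1})\big)$. By \eqref{L2} and the Cauchy--Schwarz inequality,
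\[
h_{2t}(\pi)=e^{-v}\,\mu\Big(\exp\sum_xb(x,\sigma(x))\Big)+o(1),\qquad b(x,y):=a_t(x,y)+a_t(\pi(x),y).
\]
The matrix $b$ has zero row and column sums, and $\|b\|_\infty\to0$. From $\frac1N\sum_ya_t(x,y)a_t(x',y)=a_{2t}(x,x')$ we get
\[
w_b=2Nz(2t)+2S_{2t}(\pi)\to2v+2\rho.
\]
Lemma~\ref{clt} gives $h_{2t}(\pi)\to e^{-v}e^{v+\rho}=e^\rho$.
\end{proof}

\subsection{Proof of Corollary \ref{grids} and Theorem \ref{segment}}

Consider first one coordinate. The distinct nonzero eigenvalues of the path are $\theta_j=4\sin^2(\pi j/(2n))$ for $1\le j<n$, and they are simple. Those of the cycle are $\theta_j=4\sin^2(\pi j/n)$ for $1\le j\le n/2$; they have multiplicity at most two, and exactly two for $j=1$. In both cases $\theta_1=\gamma$ and $\theta_j\ge j\gamma$. For $j=2$ the last bound follows from the double angle formula, and for $j\ge3$ from $\sin u\ge2u/\pi$ on $[0,\pi/2]$.

The eigenfunctions are sines and cosines, so the one-dimensional return probability at time $u$ is at most $n^{-1}(1+2\sum_{j\ge1}e^{-j\gamma u})$. The heat kernel in dimension $d$ is a product of $d$ one-dimensional kernels. When $e^{-\gamma u}=1/(5d)$ we thus have $Np_u(x,x)\le(1+\frac1{2d})^d<2$. Hence
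\[
\gamma T_\infty\le\log(5d)=o(d\log n)=o(\log N),
\]
and \eqref{hyp} holds for large $N$.

The product structure also gives $z(2t)=(1+o(1))Me^{-2\gamma t}$. So $Nz(2t)\to v:=e^{-s}$, and the $M$ eigenvalues equal to $\gamma$ account for this limit. Theorem~\ref{main} gives the limit of $d(t)$.

For separation, \eqref{local} reduces the problem to showing that $\min_\pi S_{2t}(\pi)\to-v$. The lower bound is in \eqref{Sformula}. On the box, let $\pi$ reflect every coordinate; then $\phi\circ\pi=-\phi$ for every eigenfunction $\phi$ with eigenvalue $\gamma$. On the torus, let $\pi$ translate every coordinate by $\lfloor n/2\rfloor$; then $\langle\phi,\phi\circ\pi\rangle=\cos(2\pi\lfloor n/2\rfloor/n)$ for every such unit eigenfunction. This equals $-1$ if $n$ is even and tends to $-1$ if $n\to\infty$. In each case \eqref{Sformula} gives $S_{2t}(\pi)\to-v$, which proves Corollary~\ref{grids}.

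Theorem~\ref{segment} is the case of the box with $d=1$. There $\gamma=\pi^2N^{-2}(1+O(N^{-2}))$, so $t=N^2(\log N+s)/(2\pi^2)$ satisfies $2\gamma t-\log N\to s$.\qed

\end{document}
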